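\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{\Large\bf Euler characteristic and $\ell^p$-cohomology of regular coverings of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Atiyah's $L^2$-index theorem, a regular covering of a finite complex with nonzero Euler characteristic has nonzero $\ell^2$-cohomology. We prove that it has nonzero unreduced $\ell^p$-cohomology for every $p$, with no assumption on the deck group. Furthermore, a single nonzero $\ell^2$-Betti number, in degree $k$, forces $\ell^p$-cohomology in a degree at most $k$ when $p\ge2$, and in a degree at least $k$ when $p\le 2$. For deck groups with the rapid decay property, $\ell^p$-acyclicity is shown to imply $\ell^2$-acyclicity. Finally, we extend the nonvanishing theorem to first order elliptic complexes, which connects the index on a closed manifold with the $L^p$-cohomology of its regular coverings.
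\end{abstract}

\section{Introduction}

Let $X$ be a connected finite CW complex, and let $Y\to X$ be a regular covering with deck group $\Gamma$. A basic result of the theory of $L^2$-invariants, due to Atiyah \cite{At} and Dodziuk \cite{Do}, is the formula
\begin{equation}\label{atiyah}
\chi(X)=\sum_{k\geq 0}(-1)^k b_k^{(2)}(Y),
\end{equation}
where $b_k^{(2)}(Y)$ is the von Neumann dimension of the space of harmonic $\ell^2$-cochains of degree $k$. Many of its applications use only the consequence that $\chi(X)\ne0$ forces $Y$ to have $\ell^2$-cohomology; see \cite{Gr93,Lo,Lu}.

We study this consequence for exponents $p\neq2$. For some statements it is enough that $X$ be of \emph{finite type}, that is, have finitely many cells in each dimension. For $1\le p\le\infty$, let $\ell^pC_i$ be the space of complex $\ell^p$-functions on the set of $i$-cells of $Y$. The cellular boundary operator and its transpose define bounded operators
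\[
\partial_i:\ell^pC_i\to\ell^pC_{i-1},\qquad \delta^i=\partial_{i+1}^{\,t}:\ell^pC_i\to\ell^pC_{i+1}.
\]

\begin{defn}
The $i$-th $\ell^p$-cohomology space of $Y$ is
\[
\ell^pH^i(Y)=\ker\delta^i/\ran\delta^{i-1}.
\]
It is called \emph{Hausdorff} if $\ran\delta^{i-1}$ is closed. The covering $Y$ is called \emph{$\ell^p$-acyclic} if $\ell^pH^i(Y)=0$ for all $i$.
\end{defn}

Dividing by the closure of the range gives the \emph{reduced} cohomology. Write
\[
\mathcal H^k(Y)=\{\omega\in\ell^2C_k:\partial_k\omega=0,\ \delta^k\omega=0\}.
\]
Then $b_k^{(2)}(Y)\neq0$ if and only if $\mathcal H^k(Y)\ne0$. Acyclic coverings do exist; for $p=2$ they were constructed by Farber and Weinberger \cite{FW}.

Gromov \cite[Section 8]{Gr93}, \cite{Gr99} raised the problem of finding what remains of von Neumann dimension, and of its consequences, when $p\ne2$; see also Pansu's survey \cite{Pa1}. For formula \eqref{atiyah}, the basic form of this problem is the following.

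\begin{ques}
Does $\chi(X)\neq0$ imply that $Y$ has nonzero $\ell^p$-cohomology for every $p$?
\end{ques}

Notions of $\ell^p$-dimension were introduced by Gournay \cite{Go} for amenable groups and by Hayes \cite{Ha} for sofic groups, while Monod and Petersen \cite{MP} found an obstruction to such a dimension for $p>2$. Nonvanishing results for homogeneous spaces, in certain ranges of $p$, were obtained by Pansu \cite{Pa2} and by Bourdon and R\'emy \cite{BR}. To our knowledge, the Question has remained open for general $\Gamma$. One difficulty is that an exact complex of Banach spaces need not split, so that acyclicity provides no bounded contracting homotopy. Our first result answers the Question affirmatively.

\begin{thm}\label{main}
Let $X$ be a connected finite CW complex of dimension $n$ with $\chi(X)\ne0$, and let $Y$ be a regular covering of $X$. Then $Y$ is not $\ell^p$-acyclic for any $1\le p\le\infty$. More generally, whenever
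\[
1\le p_{n+1}\le p_n\le\cdots\le p_0\le\infty,
\]
at least one of the natural maps $\ell^{p_{i+1}}H^i(Y)\to\ell^{p_i}H^i(Y)$, $0\le i\le n$, is nonzero.
\end{thm}

Next, we locate the degrees in which cohomology appears. This rests on a comparison theorem.

\begin{thm}\label{comparison}
Let $Y$ be a regular covering of a connected CW complex $X$ of finite type, and let $k\ge0$.
\begin{itemize}
\item[(1)] Let $2\le p<\infty$. If $\ell^pH^i(Y)=0$ for $i<k$ and $\ell^pH^k(Y)$ is Hausdorff, then the natural map $\mathcal H^k(Y)\to\ell^pH^k(Y)$ is injective.
\item[(2)] Let $1\le p\le2$ and let $X$ be finite. If $\ell^pH^i(Y)=0$ for $i>k$, then the map $\ell^pH^k(Y)\to\mathcal H^k(Y)$ induced by orthogonal projection has dense range.
\end{itemize}
\end{thm}

\begin{cor}\label{degrees}
Let $X$ be finite, and suppose that $b_k^{(2)}(Y)\neq0$. For every $2\le p<\infty$ there is an $i\le k$ with $\ell^pH^i(Y)\neq0$. For every $1\le p\le2$ there is an $i\ge k$ with $\ell^pH^i(Y)\ne0$.
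\end{cor}

\begin{rem}
\begin{itemize}
\item[(1)] For $k=1$, Theorem \ref{comparison}(1) is the classical injectivity of $\ell^2H^1\to\ell^pH^1$ for nonamenable groups.
\item[(2)] If $\Gamma$ is infinite and $1<p<\infty$, then the nonzero spaces above are infinite-dimensional; see Lemma \ref{infinite}.
\item[(3)] Theorem \ref{main} is false for reduced cohomology. Moreover, for no $p\in(1,\infty)\setminus\{2\}$ can it come from a formula like \eqref{atiyah} with nonnegative Betti numbers. Both facts follow from the known cohomology of hyperbolic space; see Proposition \ref{sharp}.
\end{itemize}
\end{rem}

Corollary \ref{degrees} shows that $\ell^p$-acyclicity kills the reduced $\ell^2$-cohomology. For a large class of groups it kills the unreduced one as well. Let $|\cdot|$ be a word length on $\Gamma$. Following Jolissaint \cite{Jo}, $\Gamma$ has the \emph{rapid decay property} if there are $C,s>0$ such that
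\begin{equation}\label{RD}
\|f*g\|_2\le C\,\|(1+|\cdot|)^sf\|_2\,\|g\|_2,\qquad f,g\in\mathbb C\Gamma.
\end{equation}

\begin{thm}\label{thmRD}
Let $X$ be finite, and suppose that $\Gamma$ has the rapid decay property. If $Y$ is $\ell^p$-acyclic for some $1\le p<\infty$, then $Y$ is $\ell^2$-acyclic.
\end{thm}

Our last theorem concerns the original setting of Atiyah. Let $M$ be a closed connected Riemannian manifold, and let
\begin{equation}\label{elliptic}
(E,D):\quad 0\longrightarrow C^\infty(M,E^0)\xrightarrow{D_0}\cdots\xrightarrow{D_{n-1}}C^\infty(M,E^n)\longrightarrow0
\end{equation}
be an elliptic complex of first order differential operators between Hermitian bundles. Its index is the alternating sum of the dimensions of its cohomology spaces. Lift the complex to a regular covering $N\to M$. With derivatives taken in the sense of distributions, put
\[
L^pH^i(N,E)=\frac{\{u\in L^p(N,E^i):Du=0\}}{\{Dv:v\in L^p(N,E^{i-1}),\ Dv\in L^p(N,E^i)\}},
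\]
and let $\mathcal H^k(N,E)$ be the space of all $u\in L^2(N,E^k)$ with $Du=0$ and $D^*u=0$.

\begin{thm}\label{thmell}
Suppose that $\mathcal H^k(N,E)\ne0$. Then $L^pH^i(N,E)\ne0$ for some $i\ge k$ if $1\le p\le2$, and for some $i\le k$ if $2\le p<\infty$. In particular, if \eqref{elliptic} has nonzero index, then its lift has nonzero $L^p$-cohomology for every $1\le p<\infty$.
\end{thm}

The proofs combine two classical devices: the stepwise construction of a homotopy on a complex of free modules, and the trace argument for Euler characteristics over group rings, as in Stallings \cite{St} and Eckmann \cite{Ec}. The point is that the homotopy need not be a bounded operator, and its entries need not belong to any algebra. In the proof of Theorem \ref{main} it is multiplied only by boundary operators, so a bimodule with a trace is sufficient.

The remaining sections are arranged in the following way. Section 2 constructs the homotopies and proves Theorem \ref{main}. Section 3 compares $\ell^p$-cycles with $\ell^2$-cycles and proves Theorem \ref{comparison}. Section 4 deals with the rapid decay property, and Section 5 with elliptic complexes. Section 6 gives applications and discusses sharpness.

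\section{The homotopies induced by a bimodule of functions}

Let $\mathbb C^\Gamma$ be the space of all complex functions on $\Gamma$, and let $\mathbb C\Gamma$ be the subspace of finitely supported ones. The convolution
\[
(ab)(g)=\sum_{\gamma\in\Gamma}a(\gamma)b(\gamma^{-1}g)
\]
is a finite sum whenever one of $a,b$ lies in $\mathbb C\Gamma$. A product of three factors is associative whenever two of them lie in $\mathbb C\Gamma$. The same holds for matrices. Let $e$ be the identity of $\Gamma$. For a square matrix $A$ over $\mathbb C^\Gamma$, set
\[
\tau(A)=\sum_jA_{jj}(e).
\]

\begin{lem}\label{trace}
Let $A$ be an $r\times s$ matrix over $\mathbb C\Gamma$, and let $B$ be an $s\times r$ matrix over $\mathbb C^\Gamma$. Then $\tau(AB)=\tau(BA)$.
\end{lem}

\begin{proof}
Both sides are equal to the finite sum $\sum_{j,l}\sum_{\gamma}A_{jl}(\gamma)B_{lj}(\gamma^{-1})$.
\end{proof}

A \emph{function bimodule} is a linear space $\mathcal M$, with $\mathbb C\Gamma\subset\mathcal M\subset\mathbb C^\Gamma$, which is invariant under left and right translations. Every $\ell^p(\Gamma)$ is a function bimodule.

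A \emph{free complex} $C$ is a sequence of integers $c_i\geq0$, $i\ge0$, together with $c_{i-1}\times c_i$ matrices $d_i$ over $\mathbb C\Gamma$ such that $d_id_{i+1}=0$. By convention $c_i=0$ for $i<0$. The matrices act by left multiplication on columns, and we write $H_i(C;\mathcal M)$ for the homology of
\[
0\longleftarrow\mathcal M^{c_0}\xleftarrow{\ d_1\ }\mathcal M^{c_1}\xleftarrow{\ d_2\ }\mathcal M^{c_2}\longleftarrow\cdots.
\]

Choose one lift of each cell of $X$, and let $\Gamma$ act on $Y$ from the right. Then the operators $\partial_i$ form a free complex $C(Y)$, in which $c_i$ is the number of $i$-cells of $X$. The transpose of left convolution by $a$ is left convolution by $\gamma\mapsto a(\gamma^{-1})$. Hence, if $X$ is finite of dimension $n$, the operators $d_j=\delta^{n-j}$ also form a free complex $C'(Y)$, and
\begin{equation}\label{reindex}
H_j(C'(Y);\ell^p(\Gamma))=\ell^pH^{n-j}(Y).
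\end{equation}

\begin{lem}\label{homotopy}
Let $C$ be a free complex, let $k\ge0$, and let $\mathcal M_{-1}\subset\mathcal M_0\subset\cdots\subset\mathcal M_{k-1}$ be function bimodules. Suppose that
\[
H_i(C;\mathcal M_{i-1})\longrightarrow H_i(C;\mathcal M_i)
\]
is zero for $0\le i<k$. Then there are $c_{i+1}\times c_i$ matrices $h_i$ over $\mathcal M_i$, $0\le i<k$, such that
\begin{equation}\label{dh}
d_{i+1}h_i+h_{i-1}d_i=I_{c_i},\qquad0\le i<k,
\end{equation}
where $h_i=0$ for $i<0$. Moreover, the matrix $z_k=I_{c_k}-h_{k-1}d_k$ has entries in $\mathcal M_{k-1}$ and satisfies $d_kz_k=0$.
\end{lem}

\begin{proof}
Let $0\le i\le k$, and suppose that $h_j$ has been constructed for $j<i$. Put $z_i=I_{c_i}-h_{i-1}d_i$. Since $\mathcal M_{i-1}$ contains $\mathbb C\Gamma$ and is invariant under right translations, $z_i$ has entries in $\mathcal M_{i-1}$. We have $d_0z_0=0$, and for $i\geq1$,
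\[
d_iz_i=d_i-(d_ih_{i-1})d_i\overset{(*)}{=}(h_{i-2}d_{i-1})d_i=0,
\]
where $(*)$ is \eqref{dh} in degree $i-1$. Thus each column of $z_i$ is a cycle with coefficients in $\mathcal M_{i-1}$. If $i<k$, then by assumption it is the image under $d_{i+1}$ of a column with coefficients in $\mathcal M_i$. These columns form a matrix $h_i$ with $d_{i+1}h_i=z_i$, which is \eqref{dh}.
\end{proof}

\begin{prop}\label{euler}
Let $C$ be a free complex with $c_i=0$ for $i>n$. If the hypothesis of Lemma \ref{homotopy} holds with $k=n+1$, then $\sum_{i=0}^n(-1)^ic_i=0$.
\end{prop}

\begin{proof}
Put $t_i=\tau(d_{i+1}h_i)$, so that $t_{-1}=t_n=0$. By \eqref{dh} and Lemma \ref{trace},
\[
c_i=\tau(d_{i+1}h_i)+\tau(h_{i-1}d_i)=t_i+t_{i-1},\qquad 0\le i\le n.
\]
The alternating sum of these identities is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that all the maps $\ell^{p_{i+1}}H^i(Y)\to\ell^{p_i}H^i(Y)$ are zero. By \eqref{reindex}, Proposition \ref{euler} applies to $C'(Y)$ with
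\[
\mathcal M_j=\ell^{p_{n-j}}(\Gamma),\qquad -1\le j\le n.
\]
It gives $(-1)^n\chi(X)=0$, a contradiction. The first assertion is the case $p_0=\cdots=p_{n+1}=p$.
\end{proof}

\section{$\ell^p$-cohomology vs. $\ell^2$-Betti numbers}

Theorem \ref{comparison} will follow from a density statement for cycles and a duality lemma. For a free complex $C$, write
\[
Z_k^p(C)=\{z\in\ell^p(\Gamma)^{c_k}:d_kz=0\}.
\]

\begin{prop}\label{density}
Let $C$ be a free complex and let $1\le p\le2$. If $H_i(C;\ell^p(\Gamma))=0$ for all $i<k$, then $Z_k^p(C)$ is dense in $Z_k^2(C)$.
\end{prop}

\begin{proof}
Since $p\le2$, we have $Z_k^p(C)\subset Z_k^2(C)$. Let $P$ be the orthogonal projection of $\ell^2(\Gamma)^{c_k}$ onto
\[
Z_k^2(C)\ominus\overline{Z_k^p(C)}.
\]
This subspace is invariant under right translations, so $P$ commutes with them. For a matrix $B$ with columns in $\ell^2(\Gamma)^{c_k}$, let $PB$ be the matrix obtained by applying $P$ to each column. Then
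\begin{equation}\label{Pright}
P(BA)=(PB)A
\end{equation}
for every matrix $A$ over $\mathbb C\Gamma$ of suitable size.

Apply Lemma \ref{homotopy} with all the bimodules equal to $\ell^p(\Gamma)$. The columns of $h_{k-1}$ lie in $\ell^2(\Gamma)^{c_k}$, and the columns of $z_k$ lie in $Z_k^p(C)$. Hence $Pz_k=0$, and \eqref{Pright} gives $PI_{c_k}=(Ph_{k-1})d_k$. Let $\epsilon_1,\ldots,\epsilon_{c_k}$ be the columns of $I_{c_k}$. Then
\[
\sum_{j=1}^{c_k}\|P\epsilon_j\|^2=\tau(PI_{c_k})=\tau\bigl((Ph_{k-1})d_k\bigr)\overset{(*)}{=}\tau\bigl(d_k(Ph_{k-1})\bigr)\overset{(**)}{=}0.
\]
Here $(*)$ is Lemma \ref{trace}, and $(**)$ holds because the range of $P$ consists of cycles. The right translates of the $\epsilon_j$ form an orthonormal basis of $\ell^2(\Gamma)^{c_k}$. Therefore $P=0$.
\end{proof}

\begin{lem}\label{duality}
Let $1<p<\infty$ and $\frac1p+\frac1q=1$. If $\ell^pH^i(Y)=0$ for $i<k$ and $\ell^pH^k(Y)$ is Hausdorff, then $H_i(C(Y);\ell^q(\Gamma))=0$ for $i<k$.
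\end{lem}

\begin{proof}
Fix $i<k$. By assumption, $\delta^i$ has closed range on $\ell^p$. Its adjoint is $\partial_{i+1}$ acting on $\ell^q$. The closed range theorem gives
\[
\ran\partial_{i+1}=(\ker\delta^i)^\perp=(\ran\delta^{i-1})^\perp=\ker\partial_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
(1) Let $q\in(1,2]$ be the conjugate exponent of $p$. By Lemma \ref{duality} and Proposition \ref{density}, $Z_k^q(C(Y))$ is dense in $Z_k^2(C(Y))$. Suppose that $\omega\in\mathcal H^k(Y)$ and $\omega=\delta^{k-1}\eta$ with $\eta\in\ell^pC_{k-1}$. Since $\partial_k$ has real coefficients,
\[
\langle z,\omega\rangle=\langle\partial_kz,\eta\rangle=0,\qquad z\in Z_k^q(C(Y)).
\]
By density, $\omega$ is orthogonal to $Z_k^2(C(Y))$. As $\omega$ belongs to this space, $\omega=0$.

(2) An $\ell^p$-coboundary is an $\ell^2$-coboundary, and hence is orthogonal to $\mathcal H^k(Y)$. So the map is well defined. Let $n=\dim X$; we may assume that $k\le n$. By \eqref{reindex}, Proposition \ref{density} applies to $C'(Y)$ in degree $n-k$. Thus the $\ell^p$-cocycles of degree $k$ are dense in the $\ell^2$-cocycles, and their projections are dense in $\mathcal H^k(Y)$.
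\end{proof}

\begin{proof}[Proof of Corollary \ref{degrees}]
If $p\ge2$ and $\ell^pH^i(Y)=0$ for all $i\le k$, then Theorem \ref{comparison}(1) gives $\mathcal H^k(Y)=0$. If $p\le2$ and $\ell^pH^i(Y)=0$ for all $i\ge k$, then Theorem \ref{comparison}(2) gives the same conclusion.
\end{proof}

We close the section with a standard observation.

\begin{lem}\label{infinite}
Let $\Gamma$ be infinite and let $1<p<\infty$. If $\ell^pH^i(Y)$ is finite-dimensional, then it is zero.
\end{lem}

\begin{proof}
The range of $\delta^{i-1}$ has finite codimension in the Banach space $\ker\delta^i$, so it is closed. Thus $\Gamma$ acts by isometries on the normed space $\ell^pH^i(Y)$. The translates $\omega\gamma$ of a cocycle $\omega$ tend to zero weakly as $\gamma\to\infty$. Their classes then tend to zero in norm, because the quotient is finite-dimensional. Hence the class of $\omega$ is zero.
\end{proof}

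\section{Acyclicity and the rapid decay property}

To prove Theorem \ref{thmRD}, we show that the homotopy of Lemma \ref{homotopy} can be chosen with exponential decay. We conjugate by an exponential weight, in the manner of Combes and Thomas, and use the following stability lemma, which goes back to Taylor \cite{Ta}.

\begin{lem}\label{stable}
Let $U\xrightarrow{A}V\xrightarrow{B}W$ be bounded operators between Banach spaces, with $\ran A=\ker B$ and $\ran B$ closed. If $B'A'=0$, and $\|A-A'\|$ and $\|B-B'\|$ are sufficiently small, then $\ran A'=\ker B'$.
\end{lem}

\begin{proof}
By the open mapping theorem, applied first to $B$ and then to $A$, there is a $c>0$ such that every $v\in V$ admits a $u\in U$ with
\[
\|u\|\le c\|v\|,\qquad\|v-Au\|\le c\|Bv\|.
\]
Suppose that $\|A-A'\|$ and $\|B-B'\|$ are at most $1/(4c)$. If $B'v=0$, then $v-A'u\in\ker B'$ and $\|v-A'u\|\le\|v\|/2$. Iterating this step and summing a geometric series, we obtain $v\in\ran A'$.
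\end{proof}

\begin{prop}\label{decay}
Let $\Gamma$ have the rapid decay property, let $C$ be a free complex, and let $1\le p\le2$. If $H_i(C;\ell^p(\Gamma))=0$ for $i<k$, then $H_i(C;\ell^2(\Gamma))=0$ for $i<k$.
\end{prop}

\begin{proof}
For $t>0$, let $W_t$ be multiplication by $\exp(t|\cdot|)$. Then
\[
\mathcal M^{(t)}=\{f\in\mathbb C^\Gamma:W_tf\in\ell^p(\Gamma)\}
\]
is a function bimodule. If $\lambda_\gamma$ denotes left translation by $\gamma$, then on $\ell^p(\Gamma)$,
\[
\|W_t\lambda_\gamma W_t^{-1}-\lambda_\gamma\|\le \exp(t|\gamma|)-1.
\]
Hence the operators $W_td_iW_t^{-1}$ form a complex of $\ell^p$-spaces, and each tends to $d_i$ in norm as $t\to0$. For $i<k$, we have $\ran d_{i+1}=\ker d_i$ and $\ran d_i$ is closed. By Lemma \ref{stable}, there is a $t>0$ such that $H_i(C;\mathcal M^{(t)})=0$ for all $i<k$.

Lemma \ref{homotopy} now gives matrices $h_i$ over $\mathcal M^{(t)}$ satisfying \eqref{dh}. Since $p\le2$, every $f\in\mathcal M^{(t)}$ satisfies $(1+|\cdot|)^sf\in\ell^2(\Gamma)$. By \eqref{RD}, left multiplication by $h_i$ is bounded on $\ell^2$. The identity \eqref{dh} holds on finitely supported columns, and hence on $\ell^2(\Gamma)^{c_i}$. So every $\ell^2$-cycle $z$ of degree $i<k$ is the boundary of $h_iz$.
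\end{proof}

\begin{proof}[Proof of Theorem \ref{thmRD}]
If $p\le2$, apply Proposition \ref{decay} to $C'(Y)$. If $p>2$, then by Lemma \ref{duality}, $C(Y)$ is exact with coefficients in $\ell^q(\Gamma)$, where $q<2$ is the conjugate exponent. By Proposition \ref{decay}, it is exact with coefficients in $\ell^2(\Gamma)$. The adjoint of an exact complex of Hilbert spaces is exact, so $Y$ is $\ell^2$-acyclic.
\end{proof}

\section{Elliptic complexes and the $L^2$-index}

In this section $\Gamma$ is the deck group of $N\to M$. The homotopies now have infinitely many columns, and we use smoothing operators to choose them summably.

Fix a relatively compact Borel fundamental domain $F\subset N$, and let $1_F$ denote multiplication by its characteristic function. The space $L_c^2$ of compactly supported $L^2$-sections is the algebraic direct sum of the spaces $L^2(\gamma F)$. We use two classes of operators between sections of the lifted bundles.
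\begin{itemize}
\item[(1)] $\mathcal S$ consists of the operators with a smooth $\Gamma$-invariant kernel supported within bounded distance of the diagonal.
\item[(2)] $\mathcal B^p$ consists of the $\Gamma$-equivariant linear maps $L_c^2\to L^p$ whose restriction to $L^2(F)$ is bounded.
\end{itemize}
Every $T\in\mathcal S$ maps $L^p$ boundedly into $L^p\cap L^\infty$, and its values are smooth. Its restriction to $L^2(F)$ is a trace class operator into $L^2(K)$, for some compact set $K$. In particular, $\mathcal S\subset\mathcal B^p$ and $\mathcal B^p\mathcal S\subset\mathcal B^p$.

We recall three facts from Atiyah \cite{At}. First, the operators in $\mathcal S$ are of $\Gamma$-trace class. Second, the operators of $\Gamma$-trace class form an ideal in the algebra of bounded equivariant operators on $L^2$, on which
\[
\Tr_\Gamma B=\Tr(1_FB1_F)
\]
is a faithful trace. Third, the index of \eqref{elliptic} equals $\sum_k(-1)^k\dim_\Gamma\mathcal H^k(N,E)$.

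Let $G$ be the Green operator of $DD^*+D^*D$ on $M$. Cut off the kernel of $D^*G$ to a small neighborhood of the diagonal, and lift the result to an operator $Q$ on $N$. Then $Q$ is bounded on $L^2$, and
\begin{equation}\label{param}
S:=I-DQ-QD\in\mathcal S,\qquad DS=SD\in\mathcal S.
\end{equation}
Since $D^2=0$, we also have
\begin{equation}\label{square}
(DS)S(DS)=0.
\end{equation}
By local elliptic estimates, which are uniform on $N$, every $u\in\mathcal H^k(N,E)$ is smooth and lies in $L^r$ for $2\le r\le\infty$.

\begin{lem}\label{parts}
Let $1\le r<\infty$, with conjugate exponent $r'$. Suppose that $v,Dv\in L^r$, and that $u\in L^{r'}$ is smooth with $D^*u=0$. Then $\langle Dv,u\rangle=0$.
\end{lem}

\begin{proof}
Since $N$ is complete, there are $\varphi_j\in C_c^\infty(N)$ with $0\le\varphi_j\le1$, $\varphi_j\to1$ pointwise and $\|d\varphi_j\|_\infty\to0$. The symbol of $D^*$ is bounded on unit covectors. Therefore
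\[
|\langle Dv,\varphi_ju\rangle|=|\langle v,[D^*,\varphi_j]u\rangle|\le C\|d\varphi_j\|_\infty\|v\|_r\|u\|_{r'}\longrightarrow0,
\]
and dominated convergence completes the proof.
\end{proof}

\begin{lem}\label{trace2}
Let $A\in\mathcal B^2$ map sections of $E^{j}$ to sections of $E^i$, and let $T\in\mathcal S$ act in the opposite direction. Then
\[
\Tr(1_FAT1_F)=\Tr(1_FTA1_F).
\]
\end{lem}

\begin{proof}
The operators $1_{\gamma F}T1_F$ are of trace class, and only finitely many of them are nonzero. Hence
\[
\begin{aligned}
\Tr(1_FAT1_F)&=\sum_\gamma\Tr(1_FA1_{\gamma F}T1_F)=\sum_\gamma\Tr(1_{\gamma F}T1_FA1_{\gamma F})\\
&\overset{(*)}{=}\sum_\gamma\Tr(1_FT1_{\gamma^{-1}F}A1_F)=\Tr(1_FTA1_F),
\end{aligned}
\]
where $(*)$ uses the equivariance of $A$ and $T$.
\end{proof}

\begin{lem}\label{lift}
Suppose that $L^pH^i(N,E)=0$. Let $z\in\mathcal B^p$ act on sections of $E^i$ and satisfy $Dz=0$. Then $zS=Dh$ for some $h\in\mathcal B^p$.
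\end{lem}

\begin{proof}
On $L^2(F)$, write $S=\sum_js_j\langle\,\cdot\,,a_j\rangle b_j$. Here $s_j\ge0$, $\sum_js_j<\infty$, and the $a_j\in L^2(F)$ and $b_j\in L^2(K)$ are unit vectors, with $K$ compact. The sections $zb_j$ are closed and bounded in $L^p$. Apply the open mapping theorem to $D$ on its maximal domain in $L^p$, equipped with the graph norm. It gives sections $v_j$, bounded in that norm, with $Dv_j=zb_j$. Define
\[
h=\sum_js_j\langle\,\cdot\,,a_j\rangle v_j
\]
on $L^2(F)$, and extend $h$ to $L^2_c$ by equivariance.
\end{proof}

\begin{prop}\label{density2}
Let $1\le p\le2$, and suppose that $L^pH^i(N,E)=0$ for all $i>k$. If $u\in\mathcal H^k(N,E)$ is orthogonal to every smooth $w\in L^p\cap L^2$ with $Dw=0$, then $u=0$.
\end{prop}

\begin{proof}
We claim that for $i=n,n-1,\ldots,k$, there are an integer $m_i\ge1$ and a map $h_{i+1}\in\mathcal B^p$, from sections of $E^{i+1}$ to sections of $E^i$, such that
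\[
z_i:=S^{m_i}-h_{i+1}(DS)\quad\text{satisfies}\quad Dz_i=0.
\]
For $i=n$, take $m_n=1$ and $h_{n+1}=0$. Suppose that the claim holds for some $i>k$. By Lemma \ref{lift}, $z_iS=Dh_i$ with $h_i\in\mathcal B^p$. Then by \eqref{square} and \eqref{param},
\[
Dh_i(DS)=z_iS(DS)=S^{m_i+1}(DS)=DS^{m_i+2}.
\]
So the claim holds for $i-1$, with $m_{i-1}=m_i+2$.

The sections $u$ in the statement form a closed $\Gamma$-invariant subspace of $\mathcal H^k(N,E)$. Let $P$ be the orthogonal projection onto it, and put $m=m_k+1$. The values of $Sz_k$ are smooth closed sections in $L^p\cap L^2$. Hence $PSz_k=0$, that is,
\[
PS^m=A(DS)\quad\text{on }L_c^2,\qquad\text{where }A=PSh_{k+1}\in\mathcal B^2.
\]
The range of $P$ consists of closed sections, so $(DS)A=0$. Lemma \ref{trace2} gives
\begin{equation}\label{zero}
\Tr_\Gamma(PS^m)=0.
\end{equation}

On the other hand, for $u$ in the range of $P$, \eqref{param} gives
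\[
S^mu=u-DQ(I+S+\cdots+S^{m-1})u.
\]
By Lemma \ref{parts}, the last term is orthogonal to $\mathcal H^k(N,E)$. Thus $PS^mP=P$, and by \eqref{zero},
\[
\Tr_\Gamma P=\Tr_\Gamma(PS^mP)=\Tr_\Gamma(PS^m)=0.
\]
Since the trace is faithful, $P=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmell}]
Let $u\in\mathcal H^k(N,E)$. We show that $u=0$ in each of the following cases.

\smallskip
\noindent Case 1. $1\le p\le2$ and $L^pH^i(N,E)=0$ for all $i\ge k$.

Every smooth closed $w\in L^p\cap L^2$ of degree $k$ is of the form $Dv$ with $v\in L^p$. Since $u\in L^{p'}$, Lemma \ref{parts} gives $\langle w,u\rangle=0$. By Proposition \ref{density2}, $u=0$.

\smallskip
\noindent Case 2. $2\le p<\infty$ and $L^pH^i(N,E)=0$ for all $i\le k$.

Let $q$ be the conjugate exponent. The cutoffs of Lemma \ref{parts} and Friedrichs mollifiers show that $C_c^\infty$ is a core for the maximal operator $D_i$ on $L^p$. Hence its adjoint is the maximal operator $D_i^*$ on $L^q$. For $i<k$, the range of $D_i$ equals $\ker D_{i+1}$ and is closed. The closed range theorem for closed operators gives
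\[
\ran D_i^*=(\ker D_i)^\perp=(\ran D_{i-1})^\perp=\ker D_{i-1}^*,\qquad i<k.
\]
So Proposition \ref{density2} applies, with exponent $q$ and in degree $n-k$, to the elliptic complex
\[
E^n\xrightarrow{D^*}E^{n-1}\xrightarrow{D^*}\cdots\xrightarrow{D^*}E^0,
\]
which has the same harmonic sections. Now $u\in L^p$ is closed, so $u=Dv$ with $v\in L^p$. By Lemma \ref{parts}, $u$ is orthogonal to every smooth $w\in L^q\cap L^2$ with $D^*w=0$. Therefore $u=0$.

\smallskip
This proves the first assertion. If the index is nonzero, then Atiyah's formula gives $\mathcal H^k(N,E)\ne0$ for some $k$, and the second assertion follows.
\end{proof}

\section{Applications to groups and manifolds}

For a group $\Gamma$ with a classifying space $X$ of finite type, $\ell^pH^i(\Gamma)$ is the $\ell^p$-cohomology of the universal covering of $X$. Theorems \ref{main} and \ref{comparison}, together with Lemma \ref{infinite}, give the following.

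\begin{cor}
Let $\Gamma$ be an infinite group.
\begin{itemize}
\item[(1)] If $\Gamma$ has a finite classifying space and $\chi(\Gamma)\ne0$, then for every $1<p<\infty$ some $\ell^pH^i(\Gamma)$ is infinite-dimensional.
\item[(2)] If $\Gamma$ has a classifying space of finite type and $b_k^{(2)}(\Gamma)\neq0$, then for every $2\le p<\infty$ some $\ell^pH^i(\Gamma)$ with $i\le k$ is infinite-dimensional.
\end{itemize}
\end{cor}

For a covering of a closed triangulated manifold and $1<p<\infty$, cellular $\ell^p$-cohomology is isomorphic to de Rham $L^p$-cohomology \cite{GKS}. We identify the two below.

\begin{cor}
Let $1<p<\infty$.
\begin{itemize}
\item[(1)] Every regular covering of a closed oriented manifold with nonzero signature has nonzero $L^p$-cohomology.
\item[(2)] Let $V$ be a holomorphic vector bundle on a compact complex manifold $M$, with $\chi(M,V)\ne0$. Then the lift of $V$ to any regular covering has nonzero $L^p$-Dolbeault cohomology.
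\item[(3)] The universal covering of a closed manifold of negative sectional curvature has nonzero $L^p$-cohomology.
\end{itemize}
\end{cor}

\begin{proof}
(1) Atiyah's theorem \cite{At} for the signature operator gives a nonzero harmonic $L^2$-form on the covering. Apply Theorem \ref{thmell} to the de Rham complex.

(2) Apply Theorem \ref{thmell} to the Dolbeault complex.

(3) The fundamental group is hyperbolic, and so has the rapid decay property \cite{dlH,Jo}. On the universal covering of a closed manifold of nonpositive curvature, zero lies in the $L^2$-spectrum of the Laplacian on forms; see \cite{Lo} and \cite[Chapter 12]{Lu}. So the covering is not $\ell^2$-acyclic, and Theorem \ref{thmRD} applies.
\end{proof}

It remains to discuss sharpness. We use the known $L^p$-cohomology of real hyperbolic space $\mathbb H^n$ for $1<p<\infty$; see \cite{Pa1,Pa2}.
\begin{itemize}
\item[(H1)] If $i-1<(n-1)/p<i$ for an integer $i$, then the $L^p$-cohomology of $\mathbb H^n$ is Hausdorff, and is nonzero exactly in degree $i$.
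\item[(H2)] If $(n-1)/p$ is an integer, then the reduced $L^p$-cohomology of $\mathbb H^n$ vanishes in all degrees.
\end{itemize}

\begin{prop}\label{sharp}
For $m\geq1$, let $X_m$ be a closed hyperbolic manifold of dimension $2m$, with universal covering $Y_m$. Thus $(-1)^m\chi(X_m)>0$ and $b_m^{(2)}(Y_m)\ne0$.
\begin{itemize}
\item[(1)] For each $1\le i\le m$ there is a $p>2$, and for each $m\le i\le 2m-1$ there is a $p<2$, such that the $\ell^p$-cohomology of $Y_m$ is concentrated in degree $i$.
\item[(2)] The reduced $\ell^3$-cohomology of $Y_2$ vanishes in all degrees.
\item[(3)] For every $1<p<\infty$ with $p\ne2$, there is an $m$ such that the $\ell^p$-cohomology of $Y_m$ is Hausdorff and concentrated in a degree $i$ with $(-1)^i\chi(X_m)<0$.
\end{itemize}
\end{prop}

\begin{proof}
Assertions (1) and (2) are immediate from (H1) and (H2). For (3), put $t_m=(2m-1)/p-m$. Then $-1<t_1<0$, and the increment $t_{m+1}-t_m=2/p-1$ is a nonzero constant of modulus less than $1$. Hence some $t_m$ lies in $(0,1)$ if $p<2$, and in $(-2,-1)$ if $p>2$. By (H1), the cohomology of $Y_m$ is then concentrated in degree $m+1$ or $m-1$, respectively.
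\end{proof}

\begin{rem}
Two points are not settled here. We do not know how large the set of exponents $p$ with vanishing reduced $\ell^p$-cohomology can be when $\chi(X)\ne0$. We also do not know whether the rapid decay property can be omitted from Theorem \ref{thmRD}.
\end{rem}

\begin{thebibliography}{99}
\bibitem{At} M. F. Atiyah, Elliptic operators, discrete groups and von Neumann algebras, \emph{Ast\'erisque} 32--33 (1976), 43--72.
\bibitem{BR} M. Bourdon and B. R\'emy, Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups, \emph{J. \'Ec. polytech. Math.} 10 (2023), 771--814.
\bibitem{Do} J. Dodziuk, De Rham--Hodge theory for $L^2$-cohomology of infinite coverings, \emph{Topology} 16 (1977), 157--165.
\bibitem{Ec} B. Eckmann, Projective and Hilbert modules over group algebras, and finitely dominated spaces, \emph{Comment. Math. Helv.} 71 (1996), 453--462.
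\bibitem{FW} M. Farber and S. Weinberger, On the zero-in-the-spectrum conjecture, \emph{Ann. of Math.} 154 (2001), 139--154.
\bibitem{GKS} V. M. Gol'dshtein, V. I. Kuz'minov and I. A. Shvedov, The de Rham isomorphism of the $L_p$-cohomology of noncompact Riemannian manifolds, \emph{Siberian Math. J.} 29 (1988), 190--197.
\bibitem{Go} A. Gournay, A dynamical approach to von Neumann dimension, \emph{Discrete Contin. Dyn. Syst.} 26 (2010), 967--987.
\bibitem{Gr93} M. Gromov, \emph{Asymptotic Invariants of Infinite Groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.
\bibitem{Gr99} M. Gromov, Topological invariants of dynamical systems and spaces of holomorphic maps I, \emph{Math. Phys. Anal. Geom.} 2 (1999), 323--415.
\bibitem{dlH} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, \emph{C. R. Acad. Sci. Paris S\'er. I} 307 (1988), 771--774.
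\bibitem{Ha} B. Hayes, An $l^p$-version of von Neumann dimension for Banach space representations of sofic groups, \emph{J. Funct. Anal.} 266 (2014), 989--1040.
\bibitem{Jo} P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, \emph{Trans. Amer. Math. Soc.} 317 (1990), 167--196.
\bibitem{Lo} J. Lott, The zero-in-the-spectrum question, \emph{Enseign. Math.} 42 (1996), 341--376.
\bibitem{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem{MP} N. Monod and H. D. Petersen, An obstruction to $\ell^p$-dimension, \emph{Ann. Inst. Fourier} 64 (2014), 1363--1371.
\bibitem{Pa1} P. Pansu, $L^p$-cohomology of symmetric spaces, in \emph{Geometry, Analysis and Topology of Discrete Groups}, International Press, 2008; arXiv:math/0701151.
\bibitem{Pa2} P. Pansu, Cohomologie $L^p$ et pincement, \emph{Comment. Math. Helv.} 83 (2008), 327--357.
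\bibitem{St} J. Stallings, Centerless groups---an algebraic formulation of Gottlieb's theorem, \emph{Topology} 4 (1965), 129--134.
\bibitem{Ta} J. L. Taylor, A joint spectrum for several commuting operators, \emph{J. Funct. Anal.} 6 (1970), 172--191.
\end{thebibliography}

\end{document}
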